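\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Blow-up for dissipative semirelativistic equations]
{On finite time blow-up for dissipative semirelativistic and wave equations
in some scaling supercritical cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that nonlinear damping can create singularities.
For the semirelativistic equation with a dissipative nonlinearity of any
sufficiently large power, there are smooth compactly supported data on $\R^{28}$
whose solutions become unbounded in finite time, although their $H^1$ norms
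decrease. Smooth solutions also blow up for the real wave equation with damping
$(\partial_t\phi)^p$, in every sufficiently high dimension and for every
sufficiently large odd $p$.
The singularity is the limit of an infinite sequence of almost free waves.
Each is emitted by the damping at the peak of the preceding one
and then focuses to a slightly greater height.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global regularity of solutions to the Cauchy problem
\begin{align}
\begin{cases}
i\partial_t u-Du=i\mu|u|^{p-1}u,&\quad t>0,\quad x\in\R^n,\\
u(0)=u_0,&\quad x\in\R^n,
\end{cases}
\label{eq:main}
\end{align}
where $D=(-\Delta)^{1/2}$, $p>1$, and $\mu\in\mathbb C$ with $|\mu|=1$.
Our main interest is the dissipative case $\mu=-1$.

That case was studied by Fujiwara, Georgiev, and Ozawa \cite{FGO}.
They showed that $\|u(t)\|_{L^2}$ and $\|\nabla u(t)\|_{L^2}$ are nonincreasing.
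They deduced global well-posedness in $H^1$ for $n\le2$,
for radial data if $n\ge3$ and $p<1+2/(n-2)$, and for small radial data if $n=p=3$.
They asked about local and global solutions for $n\ge3$ and $p\ge1+2/(n-2)$.
Local solutions exist for sufficiently regular data and nonlinearities; see \cite{D}.
Since the nonlinearity is monotone, the general theory \cite{B} also provides
global generalized solutions in $L^2$.
What these facts leave undecided is whether a smooth solution stays smooth.

The same question arises for the wave equation with nonlinear damping,
\begin{equation}
\partial_t^2\phi-\Delta\phi+|\partial_t\phi|^{p-1}\partial_t\phi=0 .
\label{eq:wave}
\end{equation}
Lions and Strauss \cite{LS} constructed global solutions with two derivatives
in $L^2$ for all $n$ and $p$.
The later results known to us point toward regularity.
The damping absorbs oscillations at a focus \cite{JMR},
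and radial solutions in $\R^3$ keep higher Sobolev regularity even for
supercritical powers \cite{TY,WY}.

We fix some notation. We write $\|\cdot\|_q$ for the norm of $L^q(\R^n)$,
$\nabla$ for the spatial gradient, and $U(t)=e^{-itD}$.
The relation $X\lesssim Y$ means $X\le CY$, and $X\sim Y$ means
$X\lesssim Y\lesssim X$.
We use the following standard local theory.
If $m>n/2$ is an integer, and either $p>m+1$ or $p$ is an odd integer, then each
$u_0\in H^m$ has a unique maximal solution in $C([0,T);H^m)$.
It depends continuously on $u_0$ and continues as long as $\|u(t)\|_\infty$
is bounded. In particular the lifespan $T$ does not depend on $m$.
The same holds for the nonlinearity $|\re u|^{p-1}\re u$,
and for \eqref{eq:wave} with $\|\partial_t\phi\|_\infty$ in place of $\|u\|_\infty$.

The scaling of \eqref{eq:main} preserves $\dot H^s$ for $s=n/2-1/(p-1)$.
Thus the $H^1$ bound is supercritical when $n\ge3$ and $p>1+2/(n-2)$.
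We prove that global regularity can fail in this range, for both equations.

\begin{Theorem}
\label{Theorem:1}
Let $n=28$, or let $n$ be a sufficiently large multiple of $28$.
There exist $f\in C_c^\infty(\R^n)$ and $p_0$ with the following property.
For every real $p\ge p_0$ and every $\mu$ with $|\mu|=1$, including $\mu=-1$,
there is $\lambda>0$ such that the solution of \eqref{eq:main} with $u_0=\lambda f$
has a finite lifespan $T$, and for some $C>0$,
\[
C^{-1}(T-t)^{-\frac1{p-1}}\le\|u(t)\|_\infty\le C(T-t)^{-\frac1{p-1}},
\qquad 0\le t<T.
\]
In particular, \eqref{eq:main} is not globally well-posed in $H^s(\R^n)$
for any $s>n/2$.
\end{Theorem}

\begin{Theorem}
\label{Theorem:2}
There exist $n_0$ and $p_0$ such that, for every $n\ge n_0$ and every odd integer
$p\ge p_0$, there are real data in $C_c^\infty(\R^n)\times C_c^\infty(\R^n)$
for which the smooth solution of \eqref{eq:wave} has a finite lifespan $T$ and
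$\sup_{t<T}\|\partial_t\phi(t)\|_\infty=\infty$.
\end{Theorem}

For odd $p$ the nonlinearities are polynomials, so the singularities do not come
from a lack of smoothness of the equation.
We know of no earlier example of blow-up from smooth data for \eqref{eq:main}
with $\mu=-1$ or for \eqref{eq:wave}.
We do not settle low dimensions such as $n=3$, or small powers such as $p=3$.

Blow-up for the focusing half-wave equation was obtained in \cite{KLR,P}.
For conservative defocusing wave and Schr\"odinger equations and systems,
we refer to \cite{T2,MRRS,SWZ,OA}.
In \cite{OA}, as here, the power is a large parameter in a fixed dimension.
The idea of producing a singularity by a configuration which copies itself to a
smaller scale appears in \cite{T1}.
Isoparametric geometry, of which our symmetry is an instance, was used for singular
solutions of elliptic equations in \cite{NTV}.

The mechanism is as follows. Put $\delta=p^{-1/2}$.
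Suppose that the modulus of a free wave has a nondegenerate space-time maximum on a
$d$ dimensional submanifold $\Sigma$ of the unit sphere.
Then the nonlinearity acts as a Gaussian source of width $\delta$ around $\Sigma$.
The wave emitted by this source is amplified by $\delta^{-\gamma}$ on its way to the
origin, where $\gamma=d-(n-1)/2$.
If $\gamma>2$, a wave of size $\delta^\gamma\ll1/p$, which is too weak to disturb
its own source, thus grows to size one.
Near the focus its shape $\Phi$ is independent of the details of the first wave.
If $|\Phi|$ again peaks on a dilate of $\Sigma$, the process repeats.
Radial symmetry is of no use here, since a radial free wave peaks at $x=0$.
We use adjoint orbits of the group $G_2$ instead.

In Section 2 we introduce the symmetry and $\Phi$, and we estimate one step of the
process under a condition (M) on the maximum of $\Phi$.
In Section 3 we iterate this step, verify (M), and prove the theorems.

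\section{A priori estimates}

Both equations are treated in the form
\begin{equation}
\partial_tv+iDv=\kappa F(v),\qquad F(v)=\mu|Pv|^{p-1}Pv,\qquad\kappa>0.
\label{eq:v}
\end{equation}
In the \emph{complex case}, $Pv=v$ and $|\mu|=1$.
In the \emph{real case}, $Pv=\re v$ and $\mu=-1$.
Let $L\ge2$ be an even integer, and put
\[
n=14L,\quad d=10L,\quad\gamma=d-\tfrac{n-1}2\ge\tfrac{13}2,\quad
m=3n(n+7),\quad\delta=p^{-1/2}.
\]
In this section $L$ is fixed and $p$ is large.
Constants do not depend on $p$ or $\mu$, and $o(1)$ denotes a quantity which tends
to $0$ as $p\to\infty$, uniformly in all other data.

\subsection{Symmetric functions}
Let $\mathfrak g\cong\R^{14}$ be the Lie algebra of the compact connected group $G_2$,
with an invariant inner product, and let $\mathfrak t\cong\R^2$ be a Cartan subalgebra.
We recall some classical facts \cite{H}.
The adjoint action is irreducible.
In suitable polar coordinates $(r,\theta)$ on $\mathfrak t$, the Weyl group
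$\mathcal W$ is generated by the reflections in the lines $\theta=0$ and $\theta=\pi/6$.
Each orbit meets the sector $0\le\theta\le\pi/6$ in exactly one point, and the
distance between two orbits is the distance between these points.
The nonzero orbits with $\theta\in\{0,\pi/6\}$ have dimension $10$.
Lebesgue measure on $\mathfrak g$ is the integral over the sector of the invariant
probability measures on the orbits, with the weight $C\varpi(y)^2dy$, where
$\varpi=r^6\sin6\theta$.

For $x=(r,\theta)$ and $y=(r',\theta')$ in $\mathfrak t$,
Harish-Chandra's formula \cite{HC} and the Jacobi--Anger expansion give
\begin{align}
\int_{G_2}e^{ix\cdot gy}dg
&=C\,\frac{\sum_{w\in\mathcal W}\det(w)e^{ix\cdot wy}}{\varpi(x)\varpi(y)}
\label{eq:HC}\\
&=\frac{2^6\,6!}{(rr')^6}\sum_{j\ge1}(-1)^{j-1}J_{6j}(rr')
\frac{\sin6j\theta}{\sin6\theta}\,\frac{\sin6j\theta'}{\sin6\theta'} .
\nonumber
\end{align}
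This kernel and $\varpi^2$ are unchanged when $\theta,\theta'$ are replaced by
$\pi/6-\theta,\pi/6-\theta'$.
Hence, on invariant functions, the substitution $\theta\mapsto\pi/6-\theta$
is unitary and commutes with the Fourier transform.

Identify $\R^n$ with $\mathfrak g^L$.
We call a function \emph{symmetric} if it depends only on the coordinates
$(r_l,\theta_l)$ of the $L$ factors, is invariant under permutations of the factors,
and is odd under each substitution $\theta_l\mapsto\pi/6-\theta_l$.
This class is preserved by $U(t)$, by $F$, and by dilations, and hence by the flow of
\eqref{eq:v}. Continuous symmetric functions vanish at the origin. Let
\[
\Sigma=\{x:\ r_l=L^{-1/2},\ \theta_l\in\{0,\pi/6\}\ \text{for all }l\}.
\]
This $d$ dimensional submanifold of the unit sphere consists of $2^L$ orbits of $G_2^L$.
Let $\sigma$ be the sum of their invariant probability measures, with the signs
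$(-1)^{\#\{l:\theta_l=\pi/6\}}$.
Let $e\in\mathfrak t^L\cap\Sigma$ be the point with all $\theta_l=0$.
For $y\in\mathfrak t^L$, let $y_l''$ be the component of $y_l$ normal to the line
$\theta=0$. The vectors fixed by all permutations and all reflections
$y_l''\mapsto-y_l''$ form the line $\R e$.

\begin{Lemma}
\label{Lemma:decay}
If $g\in C(\R)$ tends to $0$ at infinity, then
$\int|g(t+x\cdot\omega)|\,d|\sigma|(\omega)\to0$ as $|t|+|x|\to\infty$.
\end{Lemma}

\begin{proof}
Each component of $\Sigma$ is a connected real analytic manifold, and by
irreducibility it lies in no affine hyperplane.
So hyperplanes are $|\sigma|$-null. By compactness, the measure of a slab tends to $0$
with its width, uniformly in its position.
The set $\{\omega:|t+x\cdot\omega|\le\Lambda\}$ is a slab of width $2\Lambda/|x|$,
and it misses $\Sigma$ if $|t|>|x|+\Lambda$.
\end{proof}

Define the free wave
\begin{equation}
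\Phi_0(t,x)=e^{-\frac{i\pi(n-1)}4}\int_0^\infty\!\!\int_\Sigma
k^{\frac{n-1}2}e^{-k^2/2}e^{-ik(t+x\cdot\omega)}\,d\sigma(\omega)\,dk .
\label{eq:Phi}
\end{equation}
It is symmetric and real analytic, and it tends to $0$ as $|t|+|x|\to\infty$
by Lemma \ref{Lemma:decay}.
Until the end of Section 3.1 we assume the following.

\begin{itemize}
\item[(M)] The function $|P\Phi_0|$ attains its maximum $M_0$ exactly on a set
$\{t_0\}\times r_0\Sigma$ with $r_0>0$.
Its restriction to $\R\times\mathfrak t^L$ has a negative definite Hessian at
$(t_0,r_0e)$.
\end{itemize}
We put $\Phi(t,x)=M_0^{-1}\Phi_0(t_0+r_0t,r_0x)$.
Then $|P\Phi|$ has maximum $1$, attained on $\{0\}\times\Sigma$.

\subsection{Linear estimates}
Let $I=[-1/2,2]$, $|t_*|\le1/8$, and $|r_*-1|\le1/8$. Put $t_1=t_*+r_*$ and
\[
\rho(t,x)=\min\big\{1,\ \dist\big((t,x),\{t_*\}\times r_*\Sigma\big)\big\}.
\]
We consider $\kappa\lesssim\delta^{\gamma-1}$ and a source $G\in L^\infty(I;H^m)$
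such that, for a fixed $c>0$,
\begin{equation}
\delta^k|\nabla^kG|\lesssim e^{-cp\rho^2},\qquad0\le k\le n+7 .
\label{eq:source}
\end{equation}
Let $w(t)=\kappa\int_{-1/2}^tU(t-t')G(t')\,dt'$.

\begin{Lemma}
\label{Lemma:linear}
On $I\times\R^n$ we have
\begin{align}
\delta^k|\nabla^kw|&\lesssim(\delta+|t-t_*|)^\gamma&&\text{for }0\le k\le5,
\label{eq:L1}\\
|w|&\lesssim\delta^{(n+1)/2}&&\text{for }|x|\ge6.
\label{eq:L2}
\end{align}
Moreover, $w(t,x)\to0$ uniformly when both $p$ and $(|t-t_1|+|x|)/\delta$ tend to infinity.
\end{Lemma}

\begin{proof}
For $\re z>0$, the kernel of $e^{-zD}$ is
\begin{equation}
K_z(x)=\Gamma(\tfrac{n+1}2)\,\pi^{-\frac{n+1}2}\,
z\,(z+i|x|)^{-\frac{n+1}2}(z-i|x|)^{-\frac{n+1}2}.
\label{eq:Poisson}
\end{equation}
Hence $|K_{s\delta+it}(x)|\lesssim s^{-n-1}\mathcal K(t,x)$ for $0<s\le1$, where
\[
\mathcal K(t,x)=(\delta+|t|)\,
\big[(\delta+|t|+|x|)\big(\delta+\big||t|-|x|\big|\big)\big]^{-\frac{n+1}2}.
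\]
Take $\chi\in C_c^\infty([0,1))$ equal to $s^{n+1}/(n+1)!$ near $s=0$.
Integration by parts gives
\[
G=\int_0^1e^{-s\delta D}\big(\chi(s)(\delta D)^{n+2}-\chi^{(n+2)}(s)\big)G\,ds .
\]
Both $\chi$ and $\chi^{(n+2)}$ are $O(s^{n+1})$, and $D^{n+2}$ is a differential
operator because $n$ is even. Therefore, for $k\le5$,
\[
\delta^k|\nabla^kw(t,x)|\lesssim\kappa\int_I\int_{\R^n}
\mathcal K(t-t',x-y)\,e^{-cp\rho(t',y)^2}dy\,dt'.
\]
Since $\Sigma$ is a compact manifold of dimension $d$,
\[
e^{-cp\rho(t',y)^2}\lesssim e^{-cp}+\delta^{-d}\int
e^{-c(|t'-t_*|^2+|y-r_*\omega|^2)/(2\delta^2)}d|\sigma|(\omega).
\]
We have $\|\mathcal K(t)\|_1\lesssim\delta^{-n}$ for $|t|\le3$.
Also, a translation of $(t,x)$ by a distance $h$ changes $\mathcal K$ by at most a factor
$C(1+h/\delta)^{n+2}$. With $\tau=t-t_*$, we obtain
\begin{equation}
\delta^k|\nabla^kw(t,x)|\lesssim\delta^n+
\delta^{\frac{n+1}2}\int\mathcal K(\tau,x-r_*\omega)\,d|\sigma|(\omega).
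\label{eq:master}
\end{equation}
This gives \eqref{eq:L2}.

Put $h=\delta+|\tau|$.
The set where $|x-r_*\omega|\le2h$ has measure $O(h^d)$, and on it
$\mathcal K\le h^{-(n-1)/2}\delta^{-(n+1)/2}$.
Elsewhere $\mathcal K\lesssim h|x-r_*\omega|^{-n-1}$, whose integral is $O(h^{d-n})$.
Both parts contribute $O(h^\gamma)$ to \eqref{eq:master}, which proves \eqref{eq:L1}.

For the last assertion, \eqref{eq:L1} and \eqref{eq:L2} allow us to assume that $|x|\le6$
and that $|\tau|$ is bounded below. Then
\[
\delta^{\frac{n+1}2}\mathcal K(\tau,x-r_*\omega)\lesssim
\big(1+\delta^{-1}\big|\tau^2-r_*^2-|x|^2+2r_*x\cdot\omega\big|\big)^{-1}.
\]
Since $\tau+r_*\ge1/4$, we have
$|\tau^2-r_*^2-|x|^2|+|x|\gtrsim|t-t_1|+|x|$. Now apply Lemma \ref{Lemma:decay}.
\end{proof}

Next let $H$ range over a compact set of positive definite quadratic forms on
$\R\times\mathfrak t^L$ of the type
\begin{equation}
H(\tau,y)=H_1(\tau,y\cdot e)+H_2(y-(y\cdot e)e).
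\label{eq:split}
\end{equation}
There are $\alpha,\beta>0$, continuous in $H$, such that for all $k\in\R$,
\begin{equation}
\int_\R\int_{\{y_l''\ge0\text{ for all }l\}}
e^{-H(\tau,y)/2}e^{ik(\tau+y\cdot e)}\prod_l(y_l'')^2\,dy\,d\tau
=\alpha e^{-\beta^2k^2/2}.
\label{eq:gauss}
\end{equation}

\begin{Lemma}
\label{Lemma:focus}
Assume in addition that $G$ is symmetric and that, with $|\zeta|=1$,
\begin{equation}
G(t_*+\delta\tau,r_*e+\delta y)=\zeta e^{-H(\tau,y)/2}+o(1)
\label{eq:limit}
\end{equation}
locally uniformly in $(\tau,y)\in\R\times\mathfrak t^L$.
Then, uniformly on $I\times\R^n$,
\begin{equation}
w(t,x)=A\,\Phi\Big(\frac{t-t_2}\ell,\frac x\ell\Big)+o(1).
\label{eq:focus}
\end{equation}
Here, with a constant $C_0>0$ depending only on $n$ and $P$,
\begin{equation}
\ell=\beta r_0\delta,\qquad t_2=t_1+\beta t_0\delta,\qquad
A=C_0\,\zeta\,\kappa\delta^{1-\gamma}r_*^\gamma\alpha\beta^{-\frac{n+1}2}.
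\label{eq:param}
\end{equation}
\end{Lemma}

\begin{proof}
By Lemma \ref{Lemma:linear} and the decay of $\Phi$, it suffices to consider the points
$(t_1+\delta t,\delta x)$ with $(t,x)$ bounded.
By \eqref{eq:L1} with $k=0,1$, we have $\|e^{-s\delta D}w-w\|_\infty\lesssim s^{1/2}$.
So we may compute $e^{-s\delta D}w$ for fixed $s\in(0,1]$, using \eqref{eq:Poisson},
and then let $s\to0$.

The part of the source where $\rho\ge1/4$ contributes $o(1)$.
On the remaining part the kernel is $O_s(\delta^{-(n+1)/2})$.
The integral of $|G|$ over $\Lambda\delta\le\rho\le1/4$ is
$O(e^{-c\Lambda^2/2}\delta^{n+1-d})$, so this region contributes
$O_s(e^{-c\Lambda^2/2})$.
We may therefore pass to the limit on the region $\rho\le\Lambda\delta$
and then let $\Lambda\to\infty$.

Near the orbit of $r_*e$, write the source point as
$(t_*+\delta\tau,\,g(r_*e+\delta y))$, with $g\in G_2^L$ and $y_l''\ge0$.
The volume element is
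\[
(C+o(1))\,r_*^d\,\delta^{n+1-d}\prod_l(y_l'')^2\,dg\,dy\,d\tau .
\]
The time difference is $r_*+\delta(t-\tau)$, and the distance is
$r_*+\delta(y\cdot e-x\cdot ge)+O(\delta^2)$.
By \eqref{eq:Poisson}, the kernel is $1+o(1)$ times
\[
(2\pi\delta)^{-\frac{n+1}2}r_*^{-\frac{n-1}2}e^{-\frac{i\pi(n-1)}4}
\int_0^\infty k^{\frac{n-1}2}e^{-sk}e^{-ik(t+x\cdot ge-\tau-y\cdot e)}\,dk .
\]
Integrate in $(\tau,y)$ by \eqref{eq:limit} and \eqref{eq:gauss}.
By symmetry, the other components of $\Sigma$ give the same expression with the signs
defining $\sigma$. As $s\to0$, the sum tends to $AM_0^{-1}\Phi_0(t/\beta,x/\beta)$.
\end{proof}

\subsection{Nonlinear estimates}
Put $B=2\sup|\Phi|\ge2$ and $[z]=\max(|Pz|,|z|/B)$ for $z\in\mathbb C$.
Fix $\eps\in(0,1/20]$ and $R\ge6$ such that
\begin{equation}
[\Phi]\le1-10\eps\quad\text{for }|t|\ge\tfrac12,\qquad
|\Phi|\le\eps\quad\text{for }|x|\ge R,
\label{eq:eps}
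\end{equation}
and let $Q=I\times\{|x|\le R\}$.
For symmetric $v_0\in H^m$, put $V(t)=U(t+\frac12)v_0$ and consider the conditions
\begin{gather}
\|V-\Phi\|_{C^3(Q)}\le\eta,\qquad\max_Q|PV|=1,\qquad\|\nabla^mv_0\|_2\le\delta^{-n},
\label{eq:A1}\\
[V]\le1-\eps\quad\text{on }I\times\{|x|\ge R\}.
\label{eq:A2}
\end{gather}
We fix $\eta\in(0,\eps]$ so small that the following consequences of (M) hold.

Under \eqref{eq:A1}, the restriction of $|PV|$ to $\R\times\mathfrak t^L$ has a unique
critical point near $(0,e)$, and it gives the maximum over $Q$.
By uniqueness this point is fixed by permutations and reflections.
So it has the form $(t_*,r_*e)$, with $|t_*|\le1/8$ and $|r_*-1|\le1/8$.
The Hessian $H$ of $-\log|PV|$ there lies in a compact set of positive definite forms,
and it is of the type \eqref{eq:split} by the same invariance.
If \eqref{eq:A2} also holds, then for a constant $c_0\in(0,\eps]$,
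\begin{equation}
|PV|\le1-c_0\rho^2,\qquad|V|\le B\qquad\text{on }I\times\R^n .
\label{eq:peak}
\end{equation}
Finally, $\Phi(t,\cdot)$ is analytic and not identically zero, so we may also require
\begin{equation}
\sup_{1\le|x|\le2}|V(t,x)|\gtrsim1,\qquad t\in I.
\label{eq:lower}
\end{equation}

Given $v_0$ satisfying \eqref{eq:A1} and $\kappa>0$, define $\ell,t_2,A$ by
\eqref{eq:param} with $\zeta=\mu PV(t_*,r_*e)$.
They depend continuously on $(v_0,\kappa)$, and
\begin{equation}
\ell\sim\delta,\qquad|A|\sim\kappa\delta^{1-\gamma}.
\label{eq:size}
\end{equation}
In the real case $A$ is real.
We call $(v_0,\kappa)$ \emph{admissible} if \eqref{eq:A1} and \eqref{eq:A2} hold and
$1-\eps\le|A|\le1+\eps$.

\begin{Proposition}
\label{Proposition:step}
Let $p$ be large and let $(v_0,\kappa)$ be admissible.
Then the solution of \eqref{eq:v} with $v(-1/2)=v_0$ exists up to the time
$S_0=t_2-\ell/2$, and on $[-1/2,S_0]$,
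\[
\|\nabla^mv(t)\|_2\le\delta^{-m},\qquad\|v(t)\|_\infty\sim1 .
\]
The source $G=\mathbf 1_{\{t\le S_0\}}F(v)$ satisfies \eqref{eq:source} and \eqref{eq:limit}.
\end{Proposition}

\begin{proof}
Let $S\le S_0$, and suppose that $v$ exists on $[-1/2,S]$ and satisfies there
\begin{equation}
\begin{gathered}
\|\nabla^mv\|_2\le\delta^{-m},\qquad|v|\le2B,\\
|v-V|\le\delta^{-1}(\delta+|t-t_*|)^\gamma,\qquad
|Pv|\le1+\delta^3-\tfrac12c_0\rho^2 .
\end{gathered}
\label{eq:boot}
\end{equation}
These bounds hold with a margin at $t=-1/2$.
We shall improve all four, so that they extend to $S=S_0$ by continuity.
Put $G=\mathbf 1_{\{t\le S\}}F(v)$, so that $w=v-V$ for $t\le S$,
and put $\delta_1=\delta\log p$.

\textbf{The source.}
We use the Gagliardo--Nirenberg inequality
\[
\|\nabla^kg\|_\infty\lesssim\|g\|_\infty^{1-\vartheta}\|\nabla^mg\|_2^\vartheta,
\qquad\vartheta=\frac k{m-n/2}\le\frac1{2n}\quad\text{for }k\le n+7 .
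\]
By \eqref{eq:boot}, $|w|\le\delta^3$ if $|t-t_*|\le\delta_1$. Hence, for $k\le n+7$,
\begin{gather}
\|\nabla^kV\|_\infty\lesssim\delta^{-1/2},\qquad
\delta^k\|\nabla^kv\|_\infty\lesssim\delta^{-1},
\label{eq:int1}\\
\delta^k\|\nabla^kw\|_\infty\lesssim\delta^{3-(3+n/2)\vartheta}\le\delta^2
\qquad\text{if }|t-t_*|\le\delta_1 .
\label{eq:int2}
\end{gather}
By the chain rule and \eqref{eq:boot}, for $k\le m$,
\begin{equation}
|\nabla^kF(v)|\lesssim p^ke^{-c_0p\rho^2/2}
\sum_{\substack{k_1+\dots+k_j=k\\k_i\ge1}}\ \prod_i|\nabla^{k_i}v| .
\label{eq:chain}
\end{equation}
Where $\rho\ge\delta_1$, the factor $e^{-c_0p\rho^2/4}$ absorbs any fixed power of $p$.
Thus \eqref{eq:source} holds there with $c=c_0/4$.

Where $\rho\le\delta_1$, write $F(v)=\mu h^{(p-1)/2}Pv$ with $h=|Pv|^2\sim1$.
In this region $|\nabla|PV|^2|\lesssim\rho$, since the gradient vanishes at the maximum.
Also $\delta^k|\nabla^kV|\lesssim\delta^{\min(k,2)}$ by \eqref{eq:A1} and \eqref{eq:int1}.
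Together with \eqref{eq:int2}, this gives
$p\,\delta^k|\nabla^kh|\lesssim1+\rho/\delta$ for $1\le k\le n+7$. Therefore
\[
\delta^k|\nabla^kF(v)|\lesssim(1+\rho/\delta)^ke^{-c_0p\rho^2/2}
\lesssim e^{-c_0p\rho^2/4}.
\]
This proves \eqref{eq:source}, and so Lemma \ref{Lemma:linear} applies.

If $S\ge t_*+\delta_1$, then Taylor's formula for $\log|PV|$ and the bound
$p|w|\le\delta$ give \eqref{eq:limit}, and hence \eqref{eq:focus}.
If $S<t_*+\delta_1$, both sides of \eqref{eq:focus} are $o(1)$ for $t\le S$.
So \eqref{eq:focus} holds for $t\le S$ in either case.

\textbf{The pointwise bounds.}
The third bound in \eqref{eq:boot} is improved by \eqref{eq:L1}.
The second is improved by \eqref{eq:focus}, which gives
$|v|\le B+(1+\eps)B/2+o(1)$. For the fourth we claim that
\begin{equation}
|Pv|\le1+\tfrac12\delta^3-\tfrac34c_0\rho^2 .
\label{eq:better}
\end{equation}
Since $\gamma>3$, this follows from \eqref{eq:peak} and \eqref{eq:L1} when
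$|t-t_*|\le\tau_0$, for a small constant $\tau_0>0$.
At other times $\rho\ge\tau_0$.
If $|t-t_2|+|x|\ge\delta^{1/2}$, then $w=o(1)$, and \eqref{eq:peak} gives \eqref{eq:better}.
If $|t-t_2|+|x|\le\delta^{1/2}$, then $V=o(1)$ because $V(t,0)=0$.
Since $(t-t_2)/\ell\le-1/2$, we obtain from \eqref{eq:focus} and \eqref{eq:eps} that
$|Pv|\le(1+\eps)(1-10\eps)+o(1)$. This again gives \eqref{eq:better}.

\textbf{The highest derivatives.}
We use the standard product estimate
\[
\Big\|\prod_i|\nabla^{k_i}g_i|\Big\|_2\lesssim
\sum_i\|\nabla^mg_i\|_2\prod_{j\ne i}\|g_j\|_\infty,\qquad\sum_ik_i=m .
\]
With \eqref{eq:chain}, it gives
$\|\nabla^mF(v)\|_{L^2(\rho\ge\delta_1)}\lesssim\delta^{-m}$ at each time.

Now let $|t-t_*|\le\delta_1$.
Choose a cutoff $\chi$ which equals $1$ within distance $2\delta_1$ of $r_*\Sigma$,
vanishes beyond distance $4\delta_1$, and satisfies
$|\nabla^k\chi|\lesssim\delta_1^{-k}$. Then $g=p\chi\,(h-1)$ satisfies
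\[
\|g\|_\infty\lesssim(\log p)^2,\qquad\|\nabla^mg\|_2\lesssim p\,\delta^{-m}.
\]
Where $\chi=1$, we have $F(v)=\mu(1+g/p)^{(p-1)/2}Pv$ and $-p/2\le g\le1$.
On this range the derivatives of $g\mapsto(1+g/p)^{(p-1)/2}$ up to order $m$ are bounded
uniformly in $p$. The chain rule and the product estimate give
\[
\|\nabla^mF(v)\|_{L^2(\rho\le\delta_1)}\lesssim(\log p)^{2m}p\,\delta^{-m}.
\]
Since $\kappa p\lesssim\delta^{\gamma-3}$, Duhamel's formula yields
$\|\nabla^mv\|_2\le\delta^{-n}+o(1)\delta^{-m}$.

This completes the continuity argument.
The lower bound for $\|v(t)\|_\infty$ follows from \eqref{eq:lower} and \eqref{eq:focus}.
\end{proof}

Let $w$ be the wave emitted by the source in Proposition \ref{Proposition:step}.
For $t\in I$ put
\[
W(t,x)=(V+w)(t_2+\ell t,\ell x),\qquad a=\frac A{|A|}\max_Q|PW| .
\]
Then $W$ is the free wave with $W(-1/2,x)=v(S_0,\ell x)$. Define
\[
v_0'=a^{-1}W(-1/2),\qquad\kappa'=\kappa\ell|a|^{p-1}.
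\]
The substitution $v'(t,x)=a^{-1}v(t_2+\ell t,\ell x)$ turns the continuation of $v$
beyond $S_0$ into the problem \eqref{eq:v} with the coefficient $\kappa'$ and
$v'(-1/2)=v_0'$.

\begin{Proposition}
\label{Proposition:renorm}
For large $p$, the pair $(v_0',\kappa')$ depends continuously on the admissible pair
$(v_0,\kappa)$, and $v_0'$ satisfies \eqref{eq:A1}.
Its parameter $A'$ has the following properties.
\begin{enumerate}
\item If $|A|=1-\eps$, then $|A'|<1-\eps$. If $|A|=1+\eps$, then $|A'|>1+\eps$.
\item If $1-\eps\le|A'|\le1+\eps$, then $(v_0',\kappa')$ is admissible.
\end{enumerate}
\end{Proposition}

\begin{proof}
Since $V(t,0)=0$, \eqref{eq:focus} gives $W=A\Phi+o(1)$ on $Q$.
By \eqref{eq:L1}, \eqref{eq:peak}, and \eqref{eq:int1},
$\|\nabla^kW(t)\|_\infty\lesssim1$ for $k\le5$.
Since $\partial_tW=-iDW$ and $\|Dg\|_\infty\lesssim\|g\|_\infty+\|\nabla^2g\|_\infty$,
it follows that $W$ is bounded in $C^4(Q)$.
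Hence $W=A\Phi+o(1)$ in $C^3(Q)$, and $a=A+o(1)$. Moreover,
\[
\|\nabla^mv_0'\|_2\lesssim\ell^{m-n/2}\delta^{-m}\lesssim\delta^{-n/2}.
\]
This proves \eqref{eq:A1}. Continuity follows from the local theory.

By \eqref{eq:size}, $|A'|\sim p^{-1/2}|a|^{p-1}$, which gives (1).
In case (2) it gives $|a|\ge1+1/p$.
It remains to check \eqref{eq:A2}. Let $t\in I$ and $|x|\ge R$.
If $\ell|x|\ge R$, then \eqref{eq:A2} for $V$ and \eqref{eq:L2} give
\[
[W]\le1-\eps+\delta^3\le(1-\eps)|a| .
\]
If $\ell|x|\le R$, we use $t_2+\ell t\in[1/2,2]$.
By \eqref{eq:eps}, \eqref{eq:A1}, and \eqref{eq:focus},
\[
[W]\le(1-10\eps+\eta)+(1+\eps)\eps+o(1)\le(1-\eps)|a| .\qedhere
\]
\end{proof}

\section{Proof of the Theorems}

\subsection{Iteration}

\begin{Proposition}
\label{Proposition:blowup}
Assume \textup{(M)}. There is $f\in C_c^\infty(\R^n)$ such that, for all large $p$ and all
$\mu$ allowed in \eqref{eq:v}, the following holds for some $\lambda>0$.
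The solution of $\partial_tu+iDu=F(u)$ with $u(0)=\lambda f$ has lifespan $T<2$, and
$(T-t)^{1/(p-1)}\|u(t)\|_\infty$ lies between two positive constants.
Moreover, $Pu$ is unbounded in every neighborhood of $(T,0)$.
\end{Proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\R^n;[0,1])$ be radial and equal to $1$ near $0$, and put
$\chi_\Lambda=\chi(\cdot/\Lambda)$.
The Fourier transform of $\Phi(t)$ is a finite measure with finite moments of all orders.
Since $\big||\xi+\xi'/\Lambda|-|\xi|\big|\le|\xi'|/\Lambda$, we have
\[
U(t+\tfrac12)\big(\chi_\Lambda\Phi(-\tfrac12)\big)-\chi_\Lambda\Phi(t)=O(1/\Lambda)
\quad\text{in }C^3(I\times\R^n).
\]
So for a fixed large $\Lambda$, a positive multiple $f$ of $\chi_\Lambda\Phi(-1/2)$
satisfies \eqref{eq:A1} and \eqref{eq:A2} for all large $p$.

Fix such a $p$. For $u_0=\lambda f$, the function $\lambda^{-1}u(t+1/2)$ solves
\eqref{eq:v} with the pair $(f,\lambda^{p-1})$.
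Its parameter $A_0$ is proportional to $\lambda^{p-1}$.
So there is a compact interval $I_0$ of values of $\lambda$ which $|A_0|$ maps onto
$[1-\eps,1+\eps]$.

Suppose that the $j$-th pair is defined, continuous, and admissible for $\lambda$ in a
compact interval $I_j$, and that $|A_j|$ maps $I_j$ onto $[1-\eps,1+\eps]$.
By Proposition \ref{Proposition:renorm}(1) and continuity, $|A_{j+1}|$ maps some compact
interval $I_{j+1}\subset I_j$ onto $[1-\eps,1+\eps]$.
By part (2), the next pair is admissible on $I_{j+1}$. Choose $\lambda\in\bigcap_jI_j$.

During the $j$-th step the solution has the form
\[
u(t,x)=b_j\,v_j\big((t-T_j)/h_j,\,x/h_j\big),
\]
where $v_j$ is as in Proposition \ref{Proposition:step}, $h_0=1$, and
\[
h_{j+1}\sim\delta h_j,\qquad|b_j|^{p-1}h_j=\kappa_j\sim\delta^{\gamma-1}.
\]
This step lasts between $h_j$ and $1.8h_j$. So the total time $T$ is less than $2$, and
$h_{j+1}\le T-t\le2h_j$ during the $j$-th step.
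Since $\|v_j\|_\infty\sim1$, the stated rate follows.
Finally, $|Pv_j(t_*,r_*e)|\ge1/2$ by \eqref{eq:L1}.
The corresponding points tend to $(T,0)$, and $|b_j|\to\infty$.
\end{proof}

\subsection{28 dimensional case}
It remains to verify (M). Put
\begin{gather*}
\psi_j(s)=10^8j^2s^{-6}J_{12j}(s),\qquad
Y_j(\theta)=\frac{\sin12j\theta}{2j\sin6\theta}=\frac1j\sum_{i=1}^j\cos\big(6(2i-1)\theta\big),\\
\psi(s,\theta)=\sum_{j\ge1}\psi_j(s)Y_j(\theta),\qquad\Psi(s)=\psi(s,0)=\sum_{j\ge1}\psi_j(s).
\end{gather*}
The factor $10^8$ only fixes a convenient unit.
Subtracting the cases $\theta'=0$ and $\theta'=\pi/6$ of \eqref{eq:HC}, we find
\begin{equation}
\int_\Sigma e^{-ix\cdot\omega}d\sigma(\omega)=C\prod_{l=1}^L\psi(L^{-1/2}r_l,\theta_l),
\qquad C>0 .
\label{eq:product}
\end{equation}

We use the bound $|J_\nu(s)|\le(s/2)^\nu/\nu!$ \cite{W} and Landau's bound
$|J_\nu(s)|\le0.675\,\nu^{-1/3}$ \cite{La}.
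The first positive zero of $J_{12}$ exceeds $16$.
By the product formula for $J_\nu$, both $J_{12}$ and $\psi_1$ are therefore log-concave
on $(0,16)$. The power series give, rounded to four decimals,
\begin{gather*}
J_{12}(9)=0.0274,\qquad J_{12}(11)=0.1216,\qquad J_{12}(13)=0.2615,\\
J_{12}(15)=0.2367,\qquad J_{13}(11)=0.0643 .
\end{gather*}

\begin{Lemma}
\label{Lemma:Bessel}
\quad
\begin{enumerate}
\item All $\psi_j$ are positive on $(0,15]$, and $\Psi\ge5.1$ on $[9,13]$.
\item $\sum_j|\psi_j(s)|<3.4$ for $s\ge15$, and this sum tends to $0$ as $s\to\infty$.
\item $\Psi$ has exactly one critical point in $(0,15]$, and it is a nondegenerate maximum.
\end{enumerate}
\end{Lemma}

\begin{proof}
Bessel's equation reads
\begin{equation}
(s^{13}\psi_j')'=s^{11}(144j^2-36-s^2)\psi_j .
\label{eq:ode}
\end{equation}
So $\psi_j$ and $\psi_j'$ are positive for $0<s^2\le144j^2-36$.
Since $\psi_1(9)$ and $\psi_1(13)$ exceed $5.1$, log-concavity gives (1).

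For $j\ge2$ we have $144j^2-36\ge135j^2$. Monotonicity and Landau's bound give
\[
\sum_{j\ge2}\sup|\psi_j|\le10^8\cdot0.235\cdot135^{-3}\sum_{j\ge2}j^{-4}<0.79 .
\]
For $s\ge15$ we have $|\psi_1|\le10^8\cdot0.295\cdot15^{-6}<2.6$. This proves (2).

Since $6J_{12}(11)>11J_{13}(11)$, we have $\psi_1'(11)>0$. Hence $\Psi'>0$ on $(0,11]$.
At a critical point in $[11,15]$, \eqref{eq:ode} gives
\[
10^{-8}s^8\Psi''\le-(s^2-108)J_{12}(s)+\sum_{j\ge2}144j^4\frac{(s/2)^{12j}}{(12j)!}.
\]
The right side is less than $-1.5+0.2$ on $[11,13]$ and less than $-14+4$ on $[13,15]$.
So every critical point is a nondegenerate maximum, and there is at most one.
There is one because $\Psi(13)>\Psi(15)$.
\end{proof}

\begin{Lemma}
\label{Lemma:28}
In the complex case, \textup{(M)} holds for $L=2$.
\end{Lemma}

\begin{proof}
Put $b=(n+1)/4=29/4$.
Let $\E_r$ be the mean for the probability measure proportional to
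$s^{2b-1}e^{-s^2/(2r^2)}ds$ on $(0,\infty)$, and let $\|\cdot\|_{(r)}$ be its $L^2$ norm.
With $X=s^2/(2r^2)$, this measure is
\[
g(X)\frac{dX}X=2g(X)\frac{ds}s,\qquad g(X)=\frac{X^be^{-X}}{\Gamma(b)} .
\]
By Stirling's bound, $g\le\sqrt{b/2\pi}<1.1$.
Also $g\ge0.68$ on $[5,10]$, as one checks at the endpoints using $\Gamma(b)<1156$.

\textbf{The radial variable.}
Since $\|\Psi\|_{(r)}\to0$ as $r\to0$ and as $r\to\infty$, it attains its maximum $M$ at
some $\bar r$. Taking $2r^2=81/5$ and using Lemma \ref{Lemma:Bessel}(1), we get
\[
M\ge5.1\,(0.68\log2)^{1/2}>3.4 .
\]
By Lemma \ref{Lemma:Bessel}, $\Psi^2-M^2$ is thus positive on an interval $(s_1,s_2)$ and
negative outside its closure.
We use the variation diminishing argument for the Laplace transform; compare \cite{K}.
The maximality of $\bar r$ gives
\[
\E_{\bar r}(\Psi^2-M^2)=\E_{\bar r}\big(s^2(\Psi^2-M^2)\big)=0 .
\]
Let $h$ be a strictly convex function of $s^2$, integrable for $\E_{\bar r}$.
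Subtracting its secant through $s_1^2$ and $s_2^2$, we see that
$\E_{\bar r}(h\,(\Psi^2-M^2))<0$.
The choice $h=\exp(s^2/(2\bar r^2)-s^2/(2r^2))$ shows that $\|\Psi\|_{(r)}<M$ for
$r\ne\bar r$. The choice $h=s^4$ shows that the maximum is nondegenerate.

\textbf{The angle.}
The Weber--Schafheitlin formula \cite{W} gives
\[
\int_0^\infty J_\nu(s)^2s^{-13}ds=\frac{924}{2^{13}}\,\frac1{\nu\prod_{i=1}^6(\nu^2-i^2)},
\qquad\nu>6 .
\]
Hence, for all $r$ and all $j\ge2$,
\[
\|\psi_j\|_{(r)}\le10^8j^2\Big(\frac{2.2\cdot0.113}{12j}\Big)^{1/2}(135j^2)^{-3}
\le6j^{-9/2}.
\]
Let $|\theta|\le\pi/12$, so that $Y_1=\cos6\theta\ge0$.
From $1-\cos kx\le k^2(1-\cos x)$ for integers $k$, we get
$|Y_j-Y_1|\le\frac43j^2(1-Y_1)$.
Since $\psi=Y_1\Psi+\sum_{j\ge2}(Y_j-Y_1)\psi_j$ and $8\sum_{j\ge2}j^{-5/2}<3$,
\[
\|\psi(\cdot,\theta)\|_{(r)}\le Y_1\|\Psi\|_{(r)}+3(1-Y_1).
\]
As $M>3$, the left side has a unique maximum in this sector, at $(\bar r,0)$,
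and this maximum is nondegenerate.

\textbf{The time variable.}
By \eqref{eq:Phi}, \eqref{eq:product}, and the Cauchy--Schwarz inequality,
\[
|\Phi_0(t,x)|\le C\,\|\psi(\cdot,\theta_1)\|_{(r_1/\sqrt2)}\,
\|\psi(\cdot,\theta_2)\|_{(r_2/\sqrt2)},
\]
with equality at $t=0$, $x=2\bar re$.
So the maximum is attained only if $x\in2\bar r\Sigma$, and the kernel of the Hessian at
$(0,2\bar re)$ lies in the $t$ axis.
The function $\Phi_0(\cdot,2\bar re)$ is a multiple of the Fourier transform of a
probability density. Its modulus has a unique maximum at $t=0$, which is nondegenerate
because the variance is positive.
\end{proof}

\subsection{The case where $n$ is large}

\begin{Lemma}
\label{Lemma:large}
In both the complex and the real case, \textup{(M)} holds for all sufficiently large even $L$.
\end{Lemma}

\begin{proof}
In this proof limits refer to $L\to\infty$, and constants do not depend on $L$.
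Regard $\psi$ as a function on $\R^2$.
Its derivatives are bounded, since it is a restriction of the Fourier transform of a
compactly supported measure. Let $\mathcal S=\{|\theta|\le\pi/12\}$.
For $s\le15$ we have $|\psi|\le\Psi-\psi_1(1-Y_1)$ in $\mathcal S$.
So by Lemma \ref{Lemma:Bessel}, $|\psi|$ has a unique maximum in $\mathcal S$, which is
nondegenerate. Rescale $\psi$ and its argument so that this maximum is $\psi(e_1)=1$,
where $e_1=(1,0)$. Then
\begin{equation}
|\psi(y)|\le\exp(-c\min(|y-e_1|^2,1))\qquad\text{on }\mathcal S,
\label{eq:psi}
\end{equation}
and $-\nabla^2\psi(e_1)=\mathcal B=\operatorname{diag}(q,q')$ with $q,q'>0$.

By symmetry it suffices to consider $x\in\mathcal S^L$.
Put $\Pi(x)=\prod_l\psi(x_l)$ and $E=(e_1,\dots,e_1)$.
Let $\E$ be the mean in $k$ for the density proportional to $k^{2b-1}e^{-bk^2}$, where
$b=(14L+1)/4$. After dilations of $t$ and $x$, $\Phi_0$ is a real multiple of
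\[
e^{i\pi/4}\,\E\big(e^{-ikt}\Pi(kx)\big).
\]
The law of $Z=\sqrt L(k-1)$ converges to the centered Gaussian of variance $1/14$,
in total variation and with all moments.
For fixed $c>0$, the event $|k-1|\ge c$ has exponentially small probability.
Put $N(x)=\E|\Pi(kx)|$. Then $N(E)\to N_\infty=(1+q/14)^{-1/2}$.

\textbf{Localization.}
We claim that $N(x)\ge N_\infty-o(1)$ implies $|x-E|\to0$.
Indeed, there is $k_1=1+O(L^{-1/2})$ with $|\Pi(k_1x)|\ge N_\infty/2$.
Every factor then has modulus at least $N_\infty/2$, so the $x_l$ are bounded.
By \eqref{eq:psi}, $|k_1x-E|\lesssim1$, and hence $|x-E|\lesssim1$.
For bounded $Z$, the first two derivatives of $\log|\Pi(kx)|$ in $Z$ are therefore $O(1)$
and $-q+O(L^{-1/2})$. Thus, locally uniformly in $Z$,
\[
|\Pi(kx)|=\vartheta\,e^{-q(Z-z)^2/2}+o(1),
\]
where $z$ is bounded and $\vartheta\le1+o(1)$.
Taking the mean, we find $\vartheta\to1$ and $z\to0$.
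So $|\Pi(x)|\to1$, and \eqref{eq:psi} proves the claim.

Whenever $|x-E|\to0$, we have $\Pi(kx)>0$ for $|k-1|\le c$, with a small constant $c$.
Let $\E_x$ be the mean with the additional weight $|\Pi(kx)|/N(x)$.
Under $\E_x$, the variable $Z$ converges in the same sense as above to the centered
Gaussian of variance $\varsigma=1/(14+q)$.

\textbf{Concavity.}
Put $\Theta(t,x)=\E(\cos(kt-\pi/4)\Pi(kx))$.
Let $|x-E|\to0$ and $t\to\pi/4$, and let $(\tau,y)$ be a unit vector.
Write $\bar y=L^{-1/2}y\cdot E$ and $\mathcal B[y]=\sum_l\mathcal By_l\cdot y_l$,
so that $q\bar y^2\le\mathcal B[y]$. Locally uniformly in $Z$,
\[
(\partial_y\log\Pi)(kx)=-qZ\bar y+o(1),\qquad
(\partial_y^2\log\Pi)(kx)=-\mathcal B[y]+o(1).
\]
The first two derivatives of $\Pi$ at $kx$ in the direction $y$ are $O(1+Z^2)$ for
$|k-1|\le c$, and $O(L)$ for all $k$. So we may pass to the limit in the mean:
\[
\partial_{(\tau,y)}^2\Theta(t,x)
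=-N_\infty\big(\tau^2+\mathcal B[y]-q^2\varsigma\bar y^2\big)+o(1).
\]
Since $q\varsigma<1$, the Hessian of $\Theta$ is negative definite at such points.
The same computation applies to $x\mapsto\E\,\Pi(kx)$.

\textbf{The complex case.}
Let $N_1(y)=\E\,\psi(ky)^L=N(y,\dots,y)$ for $y\in\mathcal S$.
By localization and concavity, $N_1$ has a unique maximum in $\mathcal S$, which is
nondegenerate. By reflection symmetry it lies on $\theta=0$.
H\"older's inequality gives $N(x)\le\prod_lN_1(x_l)^{1/L}$.
We conclude as in the last step of Lemma \ref{Lemma:28}.

\textbf{The real case.}
Let $N$ attain its maximum $N_L$ at $x^*$. By localization, $|x^*-E|\to0$.
Evaluating $\Theta$ at $x^*$ and $t=\pi/(4\E_{x^*}k)$ gives
\[
\max|\Theta|\ge N_L\Big(1-\frac{(\pi/4)^2\varsigma+o(1)}{2L}\Big).
\]
Let $(t,x)$ maximize $|\Theta|$. Then $|x-E|\to0$ by localization, and
\[
\big|\E_xe^{itZ/\sqrt L}\big|\ge|\E_x\cos(kt-\pi/4)|
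\ge1-\frac{(\pi/4)^2\varsigma+o(1)}{2L}.
\]
Convergence in total variation implies $t/\sqrt L\to0$.
The left side is then $1-t^2(\varsigma+o(1))/(2L)$, so $|t|\le\pi/4+o(1)$.
Since also $|\cos(t-\pi/4)|\to1$, we get $t\to\pi/4$.
By concavity along the segment between two maximizers, the maximizer in
$\R\times\mathcal S^L$ is unique, and it is nondegenerate.
It is fixed by permutations and reflections, so it lies in $\R\times\R e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:1}]
Apply Proposition \ref{Proposition:blowup} in the complex case, using
Lemmas \ref{Lemma:28} and \ref{Lemma:large}.
For $s>n/2$, solutions in $C([0,T'];H^s)$ are bounded, and they are unique by an $L^2$
estimate for the difference. So none with the datum $\lambda f$ exists for $T'\ge T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:2}]
Fix $L$ as in Lemma \ref{Lemma:large}, and put $n_0=14L$.
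For large odd $p$, let $u$ be the solution given by Proposition \ref{Proposition:blowup}
in the real case. Since $n_0\ge3$, the function $\phi_0=-D^{-1}\im u(0)$ belongs to every
$H^s$. Put
\[
\phi(t)=\phi_0+\int_0^t\re u(t')\,dt' .
\]
The imaginary part of the equation gives $D\phi=-\im u$.
The real part then shows that $\phi$ is a smooth solution of \eqref{eq:wave} on
$[0,T)\times\R^{n_0}$. Here $T<2$, and $\partial_t\phi$ is unbounded near $(T,0)$.

For $n\ge n_0$, regard $\phi$ as independent of the additional variables.
Multiply its data by a function in $C_c^\infty(\R^n;\R)$ which equals $1$ for $|x|\le3$.
By finite speed of propagation, the resulting smooth solution agrees with $\phi$ in
$\{|x|\le3-t\}$ as long as both exist. So its lifespan is at most $T$.
The continuation criterion shows that its time derivative is unbounded.
\end{proof}

\end{document}
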